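\documentclass[12pt,journal,onecolumn,draftclsnofoot]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\title{Truncation of Exponents and the Complexity of Divisibility and Irreducibility for Sparse Polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $f,g\in\Z[X]$ be given by their nonzero terms, with exponents written in binary. We give a randomized
polynomial-time algorithm that decides whether the noncyclotomic part of $g$ divides $f$, and whether $f$
and $g$ have a common root other than zero and the roots of unity. In particular, divisibility by a
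polynomial without cyclotomic factors can be tested in randomized polynomial time, which answers a
challenge of Davenport and Carette. Neither the number of terms nor the degree of the factors is
restricted, and no unproved hypothesis is used. A truncation of the divisor grid treats the remaining
roots with an extra factor $2^{O(t\log t)}$ in the running time, where $t$ is the number of terms. We also
prove that testing a sparse polynomial in one variable for irreducibility over $\Q$ is coNP-hard under
deterministic reductions, and that counting its irreducible factors is \#P-hard.
\end{abstract}

\section{Introduction}\label{sec:intro}

Let $f=\sum_j a_jX^{e_j}$ be a polynomial with integer coefficients, given by the list of pairs
$(a_j,e_j)$ in binary. Its degree may be exponential in the length of the list. Long division and Euclid's
algorithm then take exponential time, and a quotient or a greatest common divisor can have exponentially
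many terms. The answer to a decision problem, however, is always short. Can one decide in polynomial time
whether one sparse polynomial divides another, whether two of them have a common root, or whether one of
them is irreducible?

Plaisted~\cite{pl} proved that the second problem is NP-hard. His reduction encodes truth assignments by
orders of roots of unity, and says nothing about other roots. The first problem has resisted
classification. Grigoriev, Karpinski, and Odlyzko~\cite{gko} placed it in coNP under the extended Riemann
hypothesis, and Giorgi, Grenet, and Perret du Cray~\cite{ggp} gave polynomial-time tests for special
divisors. Lenstra~\cite{le}, extending work of Cucker, Koiran, and Smale~\cite{cks}, finds the irreducible
factors of degree at most $d$ in time polynomial in $d$ and the input length. Filaseta, Granville, and
Schinzel~\cite{fgs} compute the greatest common divisor of two polynomials, one of them free of cyclotomic
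factors, when the number of terms and the size of the coefficients are fixed. Davenport and
Carette~\cite{dc} asked for the complexity of divisibility and, failing that, for a polynomial-time test in
the cyclotomic-free case; see also~\cite{ro}. As for the third problem, hardness is known in two
variables~\cite{kk}. In one variable, Karpinski and Shparlinski~\cite{ks} proved hardness for
squarefreeness. We know of no earlier hardness theorem for irreducibility in $\Q[X]$.

Our starting point is the work of Zhu and Wu~\cite{zw} on multiples of cyclotomic polynomials that have few
terms. They show that such a word sees only a bounded part of each prime-power axis. It splits into blocks,
and a long axis can be replaced by a short one~\cite[Th.~1 and Prop.~3]{zw}. They also use a short word
whose value at a root of unity counts the primes missing from its order~\cite[Sec.~IV]{zw}. We apply the
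truncation to the first two problems and the short word to the third.

At a root which is not a root of unity, the counterpart of their truncation is Lenstra's gap principle. It
cuts every input into blocks whose degrees are comparable with the degree of the root. Our contribution is
to use these blocks when that degree is exponentially large. The conjugates of the root form an inverse
polynomial fraction of all roots of a block, so one of them can be found by sampling. At most conjugates, a
numerical evaluation is conclusive. Testing at a random conjugate goes back to Chen and Kao~\cite{ck} and
Bl\"omer~\cite{bl}, and was used for cyclotomic integers in~\cite{bpsw}. In those works the conjugates are
known in advance. Here the minimal polynomial is unknown and may be too long to write down.

The truncation has to precede the evaluation. For example, let $g=X^2-X-1$ and
\[
 f=g+X^E+X^{2E}g .
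\]
At either root $\alpha$ of $g$, the value $f(\alpha)=\alpha^E$ is smaller than the largest term of $f$ by a
factor exponential in $E$. A direct evaluation would need on the order of $E$ digits. Cutting $f$ at its
two long gaps gives the blocks $g,1,g$, and the middle block shows at once that $g\nmid f$. No such cut is
allowed at a root of unity, as $X^E-1$ shows.

Call a complex number \emph{nontorsion} if it is neither zero nor a root of unity. Write
$g=X^m g^{\mathrm{cyc}}g^\circ$, where $g^{\mathrm{cyc}}$ is a product of cyclotomic polynomials and all
roots of $g^\circ$ are nontorsion. Theorem~\ref{main} determines, in randomized polynomial time, which
members of a list of sparse polynomials vanish together at nontorsion numbers. Although $g^\circ$ is never
computed, Corollary~\ref{cor:nontorsion} then decides the two conditions
\[
 g^\circ\mid f,\qquad \gcd(f^\circ,g^\circ)\ne1 .
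\]
The first settles the cyclotomic-free case of the problem of Davenport and Carette. The second shows that
the hardness found by Plaisted is due entirely to roots of unity. For unrestricted inputs with $t$ terms,
Corollary~\ref{cor:all} decides divisibility and coprimality with an extra factor $2^{O(t\log t)}$. It also
places their complements in the Merlin--Arthur class MA, without any form of the Riemann hypothesis.

Theorem~\ref{irr} treats irreducibility. From a family of triples it constructs a sparse polynomial whose
number of irreducible factors is
\[
 1+\#\{\text{sets meeting every triple exactly once}\}.
\]

Our algorithm has two-sided error, and we do not derandomize it. For divisors with cyclotomic factors we
prove only the bounds just stated, so the unrestricted divisibility problem remains open.

Section~\ref{sec:prelim} fixes the notation and the results that we quote. Section~\ref{sec:trunc} proves
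the two truncations, and Section~\ref{sec:alg} gives the algorithm. Section~\ref{sec:irr} contains the
reduction to irreducibility. An analytic lemma is proved in the appendix.

\section{Preliminaries}\label{sec:prelim}

\subsection{Sparse inputs and zero patterns}
An input is a list $f_1,\ldots,f_r$ of nonzero polynomials in $\Z[X]$. Its \emph{size} $s$ is its total bit
length, increased to $10$ if necessary. Write $\|f\|$ for the sum of the absolute values of the
coefficients of $f$. The list has at most $s$ terms in all, and
\[
 \deg f_i<e^s,\qquad \|f_i\|\le e^s .
\]
Logarithms are natural. The \emph{zero pattern} of $\alpha\ne0$ is the set $\{i:f_i(\alpha)=0\}$.
Conjugate numbers have the same pattern. Divisibility is understood in $\Q[X]$. Divisibility in $\Z[X]$
requires in addition only a comparison of contents. We write $\Phi_n$ for the $n$th cyclotomic polynomial.

Put $\partial=X\,d/dX$. This operator introduces no new exponents. For $\alpha\ne0$, the multiplicity
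$\ord_\alpha f$ is the least $k$ with $(\partial^kf)(\alpha)\ne0$. If $f=\sum_{j=1}^ta_jX^{e_j}$ has $t$
terms, then $\prod_{j>1}(\partial-e_j)f$ is a nonzero monomial. Hence $\ord_\alpha f<t$.

\subsection{Heights}
The Mahler measure of $F=a\prod_j(X-\alpha_j)$ is $M(F)=|a|\prod_j\max(1,|\alpha_j|)$. It is
multiplicative, and $1\le M(F)\le\|F\|$ for nonzero $F\in\Z[X]$. Reversing the coefficients does not change
it. Thus, if also $F(0)\ne0$,
\begin{equation}\label{eq:annulus}
 \sum_j\bigl|\log|\alpha_j|\bigr|\le2\log M(F).
\end{equation}
An algebraic number $\alpha\ne0$ with primitive minimal polynomial $q$ of degree $d$ has height
$h(\alpha)=d^{-1}\log M(q)$. Equivalently, $h(\alpha)=\sum_\nu n_\nu\log\max(1,|\alpha|_\nu)$, where $\nu$
runs over the places of $\Q(\alpha)$. The weights $n_\nu$ satisfy the product formula, and the Archimedean
weights sum to one. One has $h(\alpha^{-1})=h(\alpha)$. See~\cite[Ch.~1]{bg} for these facts.

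Voutier's form~\cite{vo} of Dobrowolski's theorem~\cite{do} states that $\log M(q)\ge2/(\log3d)^3$ when
$\alpha$ is nontorsion and $d\ge2$. For nontorsion $\alpha$ with $d=1$ one has $M(q)\ge2$. In both cases,
\begin{equation}\label{eq:dob}
 h(\alpha)\ge\frac1{3s^3d}\qquad(\alpha\text{ nontorsion},\ d<e^s).
\end{equation}

\subsection{Numerical subroutines}
We use two deterministic algorithms. First, for $z\in\Q(i)$, the number $e^z$ can be computed with absolute
error $2^{-b}$ in time polynomial in $b$, $|\re z|$ and the bit length of $z$~\cite{br}. The constant $\pi$
can likewise be computed in time polynomial in $b$. Second, all complex roots of a nonzero polynomial over
$\Q(i)$ can be computed with absolute error $2^{-b}$ in time polynomial in $b$, the degree and the bit
length of the coefficients~\cite{pan}. We make no attempt to optimize exponents in running times.

\section{Truncation of the exponents}\label{sec:trunc}

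\subsection{Truncation at a root of unity}
How much of an order $n$ can a polynomial with $t$ terms detect? For a prime $p$, put
$\kappa_{p,0}(m)=1$, and for $b\ge1$ put
\[
 \kappa_{p,b}(m)=
 \begin{cases}
 1,&p^b\mid m,\\
 -1/(p-1),&p^{b-1}\parallel m,\\
 0,&\text{otherwise.}
 \end{cases}
\]
The following criterion uses the relabelling of large prime axes from~\cite[Prop.~3]{zw}. A polynomial-time
test for $\Phi_n\mid f$ was first given by Cheng, Tarasov, and Vyalyi~\cite{ctv}; see also~\cite{fs}. We
need the explicit form below.

\begin{theorem}\label{cyc}
Let $E$ be a set of $t$ nonnegative integers, and let $f=\sum_{e\in E}a_eX^e\in\Z[X]$. Write
$n=n_1\prod_{p\le t}p^{b_p}$, where all prime factors of $n_1$ exceed $t$. Then $\Phi_n\mid f$ if and only
if
\begin{equation}\label{eq:gram}
 \sum_{\substack{e,e'\in E\\ n_1\mid e-e'}}a_ea_{e'}\prod_{p\le t}\kappa_{p,b_p}(e-e')=0 .
\end{equation}
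In particular, $\Phi_n\mid f$ can be decided in time polynomial in $\log n$ and the size of $f$.
\end{theorem}

\begin{proof}
Let $\zeta_m$ denote a primitive $m$th root of unity. The field $\Q(\zeta_n)$ is the tensor product over
$\Q$ of the fields $\Q(\zeta_{p^b})$ with $p^b\parallel n$. Therefore $\Phi_n\mid f$ if and only if
\[
 y=\sum_{e\in E}a_e\bigotimes_{p^b\parallel n}\zeta_{p^b}^{\,e}
\]
is zero. On the axis $p^b$, the form $\langle x,x'\rangle=\Tr(x\overline{x'})/\varphi(p^b)$ is positive
definite. It takes the value $\kappa_{p,b}(e-e')$ on the pair $\zeta_{p^b}^{\,e},\zeta_{p^b}^{\,e'}$.

Suppose $p>t$. The Gram matrix of the distinct vectors among $\zeta_{p^b}^{\,e}$, $e\in E$, has diagonal
entries one. The absolute values of the other entries in a row sum to at most $(t-1)/(p-1)<1$. These
vectors are therefore independent, and on their span we replace the form by the one making them
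orthonormal. The tensor product of the resulting forms is positive definite, and the left side
of~\eqref{eq:gram} is the squared norm of $y$. Its evaluation does not require factoring $n_1$.
\end{proof}

\begin{corollary}\label{orders}
Suppose that an input of size $s$ uses $t\ge2$ distinct exponents. In time $2^{O(t\log t)}s^{O(1)}$ one can
list orders $n$, each of $O(s^2)$ bits, such that every nonempty zero pattern of a root of unity occurs at
a root of one of these orders.
\end{corollary}

\begin{proof}
Let $E$ be the set of exponents. By~\eqref{eq:gram}, the pattern at order $n$ depends only on the partition
$\Pi$ of $E$ into classes modulo $n_1$ and on the restrictions of the $\kappa_{p,b_p}$ to $E-E$.

If all classes are singletons, the sum in~\eqref{eq:gram} is $\sum a_e^2$, and the pattern is empty.
Otherwise take the greatest common divisor of the differences within the classes. Let $\Delta_\Pi$ be its
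largest divisor with no prime factor at most $t$. Then $n_1\mid\Delta_\Pi$, so $\Delta_\Pi$ also induces
the partition $\Pi$. We may thus replace $n_1$ by one of at most $t^t$ numbers $\Delta_\Pi$.

For $p\le t$, let $V_p$ be the set of $p$-adic valuations of the nonzero elements of $E-E$. If $b\ge1$ and
neither $b-1$ nor $b-2$ lies in $V_p$, then $\kappa_{p,b}$ and $\kappa_{p,b-1}$ agree on $E-E$. Hence we may
take $b_p\in\{0\}\cup(V_p+1)\cup(V_p+2)$. This leaves at most $t^2+1$ levels on each of at most $t$ axes.
Finally $p^{b_p}\le t^2e^s$ and $\Delta_\Pi<e^s$, which gives the bound on the length of $n$.
\end{proof}

\subsection{Truncation at a nontorsion root}
Let $T\ge1$. Cut a polynomial wherever two consecutive exponents differ by more than $T$, and divide each
piece by its lowest power of $X$. We call the results its \emph{$T$-blocks}. The $T$-blocks of an input
polynomial have degree at most $sT$. Put
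\[
 \Lambda=3s^4 .
\]
The next lemma is the gap principle of~\cite{le}. We include its short proof.

\begin{lemma}\label{gap}
Let $\alpha$ be a nontorsion algebraic number of degree $d<e^s$, and let $T\ge\Lambda d$. An input
polynomial vanishes at $\alpha$ if and only if all its $T$-blocks vanish at $\alpha$.
\end{lemma}

\begin{proof}
Suppose $F(\alpha)=0$ and $\|F\|\le e^s$. Let $F=F_0+F_1$ be a cut, so that the exponents of $F_0$ are at
most $v$, those of $F_1$ are at least $u$, and $u-v>T$. Assume that $\beta=F_0(\alpha)=-F_1(\alpha)$ is
nonzero. Estimating with $F_0$ when $|\alpha|_\nu\ge1$, and with $F_1$ otherwise, gives
\[
 |\beta|_\nu\le C_\nu\max(1,|\alpha|_\nu)^v\min(1,|\alpha|_\nu)^u .
\]
Here $C_\nu=e^s$ at the Archimedean places and $C_\nu=1$ elsewhere. The product formula yields
$0\le s-(u-v)h(\alpha)$. By~\eqref{eq:dob} we get $u-v\le\Lambda d$, a contradiction. Thus both parts vanish
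at every cut, and so every block vanishes. The converse is immediate.
\end{proof}

A \emph{segment} is a sum of two or more consecutive terms of one input polynomial, divided by its lowest
power of $X$. There are at most $s^2$ segments. Each has nonzero constant term, positive degree less than
$e^s$, and norm at most $e^s$.

\begin{corollary}\label{segment}
Every nontorsion root of degree $d$ of an input polynomial is a root of a segment whose degree $D$ satisfies
$d\le D\le3s^5d$.
\end{corollary}

\begin{proof}
Take any $\Lambda d$-block of that polynomial. It vanishes at the root by Lemma~\ref{gap}, so it has at
least two terms and degree at least $d$. Its degree is at most $s\Lambda d$.
\end{proof}

\section{A polynomial-time algorithm for the nontorsion roots}\label{sec:alg}

\begin{theorem}\label{main}
There is a randomized algorithm which, on an input of size $s$, runs in time $s^{O(1)}$ and with
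probability at least $9/10$ outputs exactly the set of nonempty zero patterns of nontorsion numbers.
\end{theorem}

We prepare the proof with three lemmas. The first locates roots of a segment in a small disc. The second
bounds the number of roots at which an evaluation could mislead us, and the third identifies the pattern at
all other roots. Put
\[
 W=12s^6,\qquad A=e^{2W},\qquad B=s^{29}.
\]
Fix a segment $G$ of degree $D$, and define
\[
 \Psi(u)=G(e^{u/D}),\qquad
 \Omega_G=\{a+ib: a,b\in\Z,\ |a|\le W,\ 0\le b\le7D\}.
\]
We call the elements of $\Omega_G$ \emph{centers}. Their number lies between $14WD$ and $24WD$. A
\emph{logarithm} of $\alpha$ will mean a solution $u$ of $e^{u/D}=\alpha$.

\begin{lemma}\label{disc}
The following statements hold.
\begin{enumerate}
\item $|\Psi(u)|\le A$ whenever $|\re u|\le W+10$. For every $v\in\C$,
\[
 \max_{0\le k<s}|\Psi^{(k)}(v)|/k!\ge1/A .
\]
\item For $w\in\Omega_G$, the disc $|u-w|\le1$ contains at most $4W$ zeros of $\Psi$.
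\item Given $w\in\Omega_G$, one can compute in time $s^{O(1)}$ a list $V_w\subset\Q(i)$ of points in the
disc $|v-w|\le2$ with two properties. Every zero of $\Psi$ in $|u-w|\le1$ is within $e^{-3B}$ of a point of
$V_w$. Every point of $V_w$ is within $e^{-3B}$ of a zero of $\Psi$.
\end{enumerate}
\end{lemma}

The proof is in the appendix.

The \emph{test polynomials} of $G$ are the $\Lambda D$-blocks of all input polynomials, together with
$\partial^kG$ for $1\le k<s$. There are at most $2s$ of them, and each test polynomial $F$ satisfies
\begin{equation}\label{eq:test}
 \deg F\le3s^5D,\qquad \|F\|\le e^{s^2}.
\end{equation}
Call a root $\alpha$ of $G$ \emph{deceptive} if $0<|F(\alpha)|\le e^{-B}$ for some test polynomial $F$.

\begin{lemma}\label{deceptive}
The segment $G$ has at most $8s^7D/B$ distinct deceptive roots.
\end{lemma}

\begin{proof}
Fix a test polynomial $F$. Let $G_1$ be the product of the distinct primitive irreducible factors of $G$ of
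positive degree that do not divide $F$. If there are none, $F$ makes no root deceptive. Otherwise let $a$ be
the leading coefficient of $G_1$. The resultant $a^{\deg F}\prod_{G_1(\alpha)=0}F(\alpha)$ is a nonzero
integer. Therefore
\[
 \sum_{G_1(\alpha)=0}\log\frac{\|F\|\max(1,|\alpha|)^{\deg F}}{|F(\alpha)|}
 \le D\log\|F\|+\deg F\,\log M(G_1)\le4s^6D .
\]
We used~\eqref{eq:test} and $M(G_1)\le M(G)\le e^s$. Every summand is nonnegative, and a root with
$|F(\alpha)|\le e^{-B}$ contributes at least $B$. Summing the resulting bounds over the test polynomials
proves the lemma.
\end{proof}

\begin{lemma}\label{classify}
There is a deterministic procedure, running in time $s^{O(1)}$, with the following property. Let
$w\in\Omega_G$ and $v\in V_w$. Let $u$ be a zero of $\Psi$ with $|u-v|\le e^{-3B}$, and suppose that
$\alpha=e^{u/D}$ is not deceptive. Given $v$, the procedure correctly reports which test polynomials vanish
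at $\alpha$, and whether $\alpha$ is a root of unity.
\end{lemma}

\begin{proof}
Both $u$ and $v$ lie in the strip $|\re z|\le W+3$. For a test polynomial $F$, the derivative of
$F(e^{z/D})$ on this strip is bounded, by~\eqref{eq:test}, by
\[
 3s^5e^{s^2}e^{3s^5(W+3)}\le e^{s^{13}}\le e^B .
\]
Evaluating $F(e^{v/D})$ with error at most $e^{-2B}$ thus gives $F(\alpha)$ with error at most $2e^{-2B}$.
This takes polynomial time, since every exponent of $F$ is at most $3s^5D$. As $F(\alpha)$ is either zero
or larger than $e^{-B}$ in absolute value, we can tell which case holds.

Next compute a rational number $y$ within $e^{-3B}$ of $\im v/(2\pi D)$. Run through the continued fraction
convergents $k/n$ of $y$ with $n\le2D^2$. For each, make a numerical comparison that succeeds if
$|v-2\pi iDk/n|\le e^{-3B}$ and fails if this distance exceeds $e^{-2B}$. Also decide whether $\Phi_n\mid G$
by Theorem~\ref{cyc}. Report a root of unity if some convergent passes both tests.

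Suppose $\alpha$ has finite order $n$. Then $\sqrt{n/2}\le\varphi(n)\le D$, and $u=2\pi iDk/n$ with
$\gcd(k,n)=1$. Since $|y-k/n|\le2e^{-3B}<1/(2n^2)$, Legendre's criterion shows that $k/n$ is a convergent
of $y$. It passes both tests.

Conversely, suppose $k/n$ passes both tests. Then $u'=2\pi iDk/n$ is a zero of $\Psi$ with
$|u'-u|\le2e^{-2B}$. We show that $u'=u$. The multiplicity $m$ of the zero $u$ is less than $s$ by
Lemma~\ref{disc}. Since $\Psi^{(m)}(u)=D^{-m}(\partial^mG)(\alpha)$ and $\alpha$ is not deceptive,
\[
 |\Psi^{(m)}(u)|/m!\ge e^{-B-2s^2}.
\]
By Cauchy's estimate, every Taylor coefficient of $\Psi$ at $u$ has absolute value at most $A$. For
$0<|z|\le2e^{-2B}$ it follows that
\[
 |\Psi(u+z)/z^m|\ge e^{-B-2s^2}-2A|z|\ge e^{-B-2s^2}-4e^{2W-2B}>0 .
\]
Hence $u'=u$, and $\alpha$ is a root of unity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
\emph{The algorithm.}
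For each segment $G$, of degree $D$, draw $s^{24}$ independent uniform centers $w\in\Omega_G$. Compute each
list $V_w$ and apply Lemma~\ref{classify} to its points. Discard a point if a root of unity is reported.
Otherwise record the set of indices $i$ for which all $\Lambda D$-blocks of $f_i$ are reported to vanish.
Output the nonempty sets recorded. At most $s^{26}$ centers are drawn, so the running time is polynomial.

\emph{Every recorded set is a pattern.}
Fix $G$ and a root $\alpha$ of $G$. Its logarithms are $2\pi D$ apart, so at most three have imaginary part
in $[-3,7D+3]$. Each is within distance three of at most $49$ centers. By Lemma~\ref{deceptive}, a random
center is within distance three of a logarithm of a deceptive root with probability at most
\[
 \frac{147\cdot8s^7D/B}{14WD}=\frac{7s}{B}.
\]
The probability that this happens for some center drawn is at most $7s^{27}/B\le0.07$. Assume that it does
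not happen.

Let $v\in V_w$ for a center $w$ that was drawn. There is a zero $u$ of $\Psi$ within $e^{-3B}$ of $v$, and
any such zero has $|u-w|\le3$. Thus $\alpha=e^{u/D}$ is not deceptive, and all reports about it are correct.
If $v$ is not discarded, then $\alpha$ is nontorsion of degree at most $D$. By Lemma~\ref{gap} with
$T=\Lambda D$, the recorded set is the zero pattern of $\alpha$.

\emph{Every pattern is recorded.}
Let $q$ be a primitive irreducible factor of an input polynomial, of degree $d\ge1$, whose roots are
nontorsion. Choose a segment $G$ as in Corollary~\ref{segment}, so that $q\mid G$ and $D\le3s^5d$.
By~\eqref{eq:annulus}, at least $d/2$ roots $\alpha$ of $q$ satisfy $|\log|\alpha||\le4s/d$. Each of these
has a logarithm $u$ with
\[
 |\re u|\le4sD/d\le W,\qquad 0\le\im u<2\pi D,
\]
and this logarithm is within distance one of a center. By Lemma~\ref{disc}, one center accounts for at most
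$4W$ of them. The unit disc about a random center therefore contains a logarithm of a root of $q$ with
probability at least
\[
 \frac{d/(8W)}{24WD}\ge\frac1{82944\,s^{17}}\ge s^{-22}.
\]
All $s^{24}$ draws miss with probability at most $e^{-s^2}$. There are at most $se^s$ factors $q$, so the
probability that some factor is missed is less than $0.01$.

If $q$ is not missed, some $v\in V_w$ lies within $e^{-3B}$ of a logarithm of one of its roots. Under the
assumption of the preceding step, $v$ is not discarded and the common pattern of the roots of $q$ is
recorded. Simulating the uniform draws by polynomially many coin tosses adds less than $0.01$ to the error
probability. The total is less than $1/10$.
\end{proof}

\subsection{Divisibility and common roots}

\begin{corollary}\label{cor:nontorsion}
Given nonzero sparse $f,g\in\Z[X]$, one can compute in randomized polynomial time the set of pairs
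$(\ord_\alpha f,\ord_\alpha g)\ne(0,0)$ with $\alpha$ nontorsion. Consequently the following problems are in
BPP.
\begin{enumerate}
\item Decide whether $g^\circ\mid f$. In particular, decide whether $g\mid f$ when $g$ has no cyclotomic
factor.
\item Decide whether $f$ and $g$ have a common nontorsion root.
\item Decide whether $g^\circ$ is squarefree, and whether it is constant.
\end{enumerate}
\end{corollary}

\begin{proof}
Let $t$ bound the number of terms of $f$ and of $g$. Apply Theorem~\ref{main} to the nonzero polynomials
among $\partial^kf$ and $\partial^kg$, $0\le k<t$. This list has polynomial size, and the zero pattern of
$\alpha$ determines both multiplicities. Each listed property is a condition on the resulting pairs. For
example, $g^\circ\mid f$ holds precisely when $\ord_\alpha g\le\ord_\alpha f$ in every pair. The
multiplicities at zero, needed for $g\mid f$, are the lowest exponents of $f$ and $g$.
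\end{proof}

\begin{corollary}\label{cor:all}
Let $f,g$ be nonzero sparse polynomials of total size $s$ with $t\ge2$ terms in all. One can decide whether
$g\mid f$, and whether $\gcd(f,g)=1$ in $\Q[X]$, in randomized time $2^{O(t\log t)}s^{O(1)}$. Nondivisibility
and the existence of a common root both belong to MA.
\end{corollary}

\begin{proof}
Zero and the nontorsion roots are covered by Corollary~\ref{cor:nontorsion}. The list of derivatives used
there has at most $t$ distinct exponents. Apply Corollary~\ref{orders} to this list, and find the pattern at
each listed order by Theorem~\ref{cyc}. This gives all pairs of multiplicities at roots of unity. If one of
them witnesses nondivisibility or a common root, the corresponding order is a certificate of polynomial
length. Each of the two languages is therefore the union of a language in BPP and a language in NP.
\end{proof}

\section{Exact hitting sets and irreducibility}\label{sec:irr}

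Let $\mathcal J$ be a nonempty family of three-element subsets of $[k]=\{1,\ldots,k\}$. An \emph{exact
hitting set} is a subset of $[k]$ that meets every member of $\mathcal J$ in exactly one element. Deciding
whether one exists is the monotone one-in-three satisfiability problem, which is NP-complete~\cite{sch}.
Counting them is \#P-complete~\cite{ch}.

Let $p_1,\ldots,p_k$ be the first $k$ odd primes and put $N=p_1\cdots p_k$. As in~\cite{pl}, we encode
subsets by divisors. For $d\mid N$, write $S_d=\{i:p_i\nmid d\}$. The map $d\mapsto S_d$ is a bijection onto
the subsets of $[k]$.

\begin{theorem}\label{irr}
From $\mathcal J$ one can compute in deterministic polynomial time a primitive sparse polynomial
$R\in\Z[X]$ such that
\begin{equation}\label{eq:factor}
 R=R_0\prod_{\substack{d\mid N\\ S_d\text{ is an exact hitting set}}}\Phi_{4d},
\end{equation}
where $R_0$ is irreducible over $\Q$ and of positive degree. All roots of $R$ are simple and lie on the unit
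circle, and its coefficients are bounded by a polynomial in $k$.

Hence irreducibility of sparse polynomials over $\Q$ is coNP-hard under deterministic many-one reductions,
and counting their irreducible factors is \#P-hard.
\end{theorem}

\begin{proof}
\emph{The construction.}
For $J\in\mathcal J$ put $p_J=\prod_{i\in J}p_i$. In $\Q[Y]/(Y^N-1)$, take the word of Zhu and
Wu~\cite[Sec.~IV]{zw},
\[
 Z_J=1-\sum_{i\in J}p_i^{-1}\sum_{j=0}^{p_i-1}Y^{jN/p_i},
 \qquad\text{and set}\qquad
 H=\sum_{J\in\mathcal J}(p_JZ_J)^2 .
\]
At a root of unity $\xi$ of order $d\mid N$, the inner sum equals $p_i$ if $p_i\nmid d$ and vanishes
otherwise. Thus $Z_J(\xi)=1-|J\cap S_d|$. It follows that $H(\xi)=0$ if and only if $S_d$ is an exact
hitting set. In particular $H\ne0$, as one sees by taking $d=N$.

Represent $H$ by a Laurent polynomial with exponents of absolute value at most $(N-1)/2$. It has integer
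coefficients and satisfies $H(Y^{-1})=H(Y)$. Since $\|p_JZ_J\|\le4p_J$, we have
$\|H\|\le16|\mathcal J|p_k^6$, which is polynomial in $k$. By trial division, find the least prime
$\ell>\|H\|$. It is at most $2\|H\|$. Define
\[
 R(X)=\ell(X^{2N}+1)+X^NH(-X^2).
\]
The last summand has exponents between $1$ and $2N-1$. Its nonzero coefficients have absolute value less
than $\ell$. Thus $R$ is primitive, of degree $2N$, with leading coefficient $\ell$. Its exponents have
$O(k\log k)$ bits, and the whole construction takes polynomial time.

\emph{Only one factor is not cyclotomic.}
For real $\theta$, the number
\[
 e^{-iN\theta}R(e^{i\theta})=2\ell\cos N\theta+H(-e^{2i\theta})
\]
is real. At $\theta=\pi j/N$ it has sign $(-1)^j$, because $\|H\|<\ell$. The resulting sign changes give $2N$
distinct roots on the unit circle, and these are all the roots of $R$.

Factor $R$ into primitive irreducible polynomials with positive leading coefficients. As $\ell$ is prime,
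exactly one factor $R_0$ is not monic. It has positive degree and is not cyclotomic. Every other factor is
monic with all roots on the unit circle, so it is cyclotomic by Kronecker's theorem.

\emph{The cyclotomic factors.}
Suppose that $R(\zeta)=0$ for a root of unity $\zeta$. Then
\[
 \zeta^N+\zeta^{-N}=-H(-\zeta^2)/\ell .
\]
The left side is an algebraic integer. All conjugates of the right side have absolute value less than one.
Taking the norm shows that both sides vanish. Hence $R(\zeta)=0$ if and only if $\zeta^{2N}=-1$ and
$H(-\zeta^2)=0$. The first condition says that $\zeta$ has order $4d$ for some $d\mid N$, and then $-\zeta^2$
has order $d$. The second then says that $S_d$ is an exact hitting set. Since $R$ has simple roots, this
proves~\eqref{eq:factor}. The two hardness statements follow.
\end{proof}

For example, take $k=3$ and let $\mathcal J$ consist of the single triple $[3]$. Then $N=105$, and the exact
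hitting sets are the three singletons. They correspond to $d=15,21,35$. The polynomial $R$ has degree $210$
and equals $R_0\Phi_{60}\Phi_{84}\Phi_{140}$, with $R_0$ irreducible of degree $122$.

\appendices

\section{Zeros of a segment in one disc}\label{app:disc}

We prove the three parts of Lemma~\ref{disc} in order. Write
\[
 \Psi(u)=\sum_{j=0}^{t-1}a_je^{\lambda_ju},\qquad
 0=\lambda_0<\lambda_1<\cdots<\lambda_{t-1}=1 .
\]
Here $t\le s$, the $a_j$ are nonzero integers, and $\lambda_j\ge1/D>e^{-s}$ for $j\ge1$.

\subsection{Upper and lower bounds}
On the strip $|\re u|\le W+10$ we have $|\Psi(u)|\le e^{s+W+10}\le A$. For the lower bound, note that
\[
 \prod_{j=1}^{t-1}\Bigl(\frac{d}{du}-\lambda_j\Bigr)\Psi=a_0\prod_{j=1}^{t-1}(-\lambda_j).
\]
The right side has absolute value at least $e^{-s^2}$. The operator on the left has order less than $s$, and
the absolute values of its coefficients sum to at most $2^s$. At every $v\in\C$, some $k<s$ therefore
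satisfies
\[
 |\Psi^{(k)}(v)|/k!\ge e^{-s^2}2^{-s}s^{-s}\ge e^{-3s^2}\ge1/A .
\]

\subsection{The number of zeros}
Let $w+z_1,\ldots,w+z_m$ be the zeros with $|z_j|\le1$, counted with multiplicity. Divide $\Psi(w+z)$ by the
factors $10(z-z_j)/(100-\overline{z_j}z)$. These have modulus one on $|z|=10$, so the quotient is bounded by
$A$ on $|z|\le10$. On $|z|\le1$, each factor has modulus at most $20/99<1/e$. Hence
$\max_{|z|\le1}|\Psi(w+z)|\le Ae^{-m}$. By Cauchy's estimate and the first part, this maximum is at least
$1/A$. Thus $m\le2\log A=4W$.

\subsection{Approximation of the zeros}
Let $\rho=2^{-6B-1}$, so that $2\rho\le e^{-3B}$. We first show that a small value forces a nearby zero.
Suppose that an entire function $f$ satisfies
\begin{equation}\label{eq:local}
 \max_{|u-v|\le\rho}|f(u)|\le2A,\qquad
 \max_{0\le k<s}|f^{(k)}(v)|/k!\ge\frac1{2A},
\end{equation}
and has no zero in $|u-v|<\rho$. Then $\log(2A/|f|)$ is a nonnegative harmonic function on this disc. By
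Harnack's inequality, $|f(u)|\le(2A)^{2/3}|f(v)|^{1/3}$ when $|u-v|=\rho/2$. Cauchy's estimate now gives
\[
 |f(v)|\ge(\rho/2)^{3s}(2A)^{-5}.
\]
Let $\eta$ be a power of two smaller than the right side, with $\log(1/\eta)=s^{O(1)}$. We have shown that
\eqref{eq:local} and $|f(v)|\le\eta$ together imply that $f$ has a zero within $\rho$ of $v$.

The $k$th Taylor coefficient of $\Psi$ at $w$ equals $\sum_ja_j\lambda_j^ke^{\lambda_jw}/k!$, and its
absolute value is at most $A10^{-k}$. On $|u-w|\le5$, the terms of degree greater than $m$ thus contribute at
most $A2^{-m}$. Truncating at $m=O(\log(A/\eta))$ and rounding the coefficients, we compute in polynomial
time a polynomial $P$ over $\Q(i)$ with
\[
 |P(u)-\Psi(u)|\le\eta\qquad(|u-w|\le5).
\]
At a point $v$ with $|v-w|\le3$, the Taylor coefficients of $P$ and $\Psi$ differ by at most
$\eta\le1/(2A)$. Both functions therefore satisfy~\eqref{eq:local} at every such point.

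Approximate all roots of $P$ to within $\rho$, and let $V_w$ consist of the approximations in $|v-w|\le2$.
If $\Psi(u)=0$ and $|u-w|\le1$, then $|P(u)|\le\eta$. So $P$ has a root within $\rho$ of $u$, and $V_w$ has a
point within $2\rho$ of $u$. Conversely, each $v\in V_w$ is within $\rho$ of a root $v'$ of $P$. Since
$|\Psi(v')|\le\eta$, there is a zero of $\Psi$ within $\rho$ of $v'$, hence within $2\rho$ of $v$. This
completes the proof of Lemma~\ref{disc}.\hfill$\square$

\end{document}
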